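\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{alphatheorem}{Theorem}
\renewcommand*{\thealphatheorem}{\Alph{alphatheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\N}{\mathbb N}
\newcommand{\I}{\mathbb I}\newcommand{\bI}{\I_\bullet}\newcommand{\wI}{\I_\circ}
\newcommand{\bw}{w_\bullet}\newcommand{\ff}{\mathbf f}\newcommand{\U}{\mathbf U}
\newcommand{\tU}{\widetilde{\mathbf U}}\newcommand{\tUi}{\widetilde{\mathbf U}^\imath}
\newcommand{\tB}{\widetilde{\mathbf B}}\newcommand{\bC}{\mathbf C}
\newcommand{\tC}{\widetilde{\mathbf C}}\newcommand{\bP}{\mathbf P}
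\newcommand{\bL}{\mathbf L}\newcommand{\bS}{\mathbf S}\newcommand{\bT}{\mathbf T}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cK}{\mathcal K}\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}\newcommand{\cN}{\mathcal N}\newcommand{\cM}{\mathcal M}
\newcommand{\ov}{\overline}\newcommand{\tk}{\widetilde k}\newcommand{\lr}[1]{{}_{#1}r}
\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Br}{Br}

\begin{document}
\title[Dual canonical bases beyond quasi-split type]{Dual canonical bases for $\mathrm i$quantum groups beyond quasi-split type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 17B37, 20G42}
\keywords{iquantum groups, dual canonical bases, braid group symmetries, Letzter map}

\begin{abstract}
We construct a dual canonical basis for the universal iquantum group of every Satake diagram of finite type, and show that it is permuted by the full ibraid group. This was previously known for quasi-split diagrams. Up to sign, the basis consists of the bar-invariant integral elements of norm $1+O(v^{-1})$ for a braid-invariant bilinear form. For Drinfeld doubles, this description proves the conjecture of Berenstein and Greenstein that the quantum traces of simple modules belong, up to an explicit sign, to the double canonical basis.
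\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\tU$ be the Drinfeld double quantum group of a semisimple Lie algebra. The dual canonical bases of its two halves extend to a basis of all of $\tU$. Such an extension was found by Qin \cite{Qin16} in type ADE, using quiver varieties, and by Berenstein and Greenstein \cite{BG17a} in all finite types, using Heisenberg doubles. We write $\tC$ for the double canonical basis of \cite{BG17a}.

A Satake diagram $(\I=\bI\sqcup\wI,\tau)$ determines a coideal subalgebra $\tUi\subset\tU$, the universal version of the iquantum groups of Letzter \cite{Let99}. The diagram is quasi-split if the set $\bI$ of black nodes is empty. For quasi-split diagrams of type ADE other than AIII$_{2r}$, Lu and Wang \cite{LW21} constructed a dual canonical basis of $\tUi$ geometrically, and Lu and Pan \cite{LP25} proved its braid invariance. Chen, Lu, Pan, Ruan and Wang \cite{CLPRW} then used iHopf algebras to obtain the basis and its braid invariance for all quasi-split diagrams of finite type, and showed that it equals $\tC$ in diagonal type. They left the case of diagrams with black nodes as an open problem.

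Several ingredients are available in that case. Wang and Zhang \cite{WZ23} constructed an action of $\Br(W_\bullet)\rtimes\Br(W^\circ)$ on $\tUi$, where $W_\bullet$ is the Weyl group of $\bI$ and $W^\circ$ is the relative Weyl group. The Letzter map \cite{Let19,KY21} identifies an iquantum group, as a vector space, with a subalgebra of parabolic type, and Kolb and Yakimov \cite{KY26} proved that the resulting star product is short. Song and Zhang \cite{SZ25} obtained braid-invariant integral forms with PBW bases, over a localization of $\cZ=\Z[v^{\frac12},v^{-\frac12}]$.

The goal of this paper is to construct the dual canonical basis, and prove its braid invariance, for all Satake diagrams of finite type.
\vspace{2mm}

Let $\bP\subset\tU$ be generated by all the $F_i$, the black $E_j$, and the Cartan part of $\tUi$. It is spanned by $\tC_\bP=\tC\cap\bP$. Let $\iota:\bP\to\tUi$ be the inverse of the Letzter map, and put $\tUi_\cZ=\tUi\cap\cZ\tC$.

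\begin{alphatheorem}[Proposition \ref{prop:integral}, Theorem \ref{thm:basis}]\label{thmA}
For any Satake diagram of finite type and any $c\in\tC_\bP$, there is a unique bar-invariant element
\[
C^\imath_c\in\iota(c)+\sum_{c'\in\tC_\bP}v^{-1}\Z[v^{-1}]\,\iota(c').
\]
These elements form a $\cZ$-basis $\tC^\imath$ of the algebra $\tUi_\cZ$.
\end{alphatheorem}

For $\bI=\emptyset$ this is the basis of \cite[Theorem B]{CLPRW}, and for $\bI=\I$ it is $\tC$. The integrality argument uses divided commutators, as in \cite{SZ25}, but requires no localization.

The next result is new already for quasi-split diagrams and for $\tU$. We introduce a linear functional $\tr$ and an automorphism $D^\imath$, and set $\langle x,y\rangle_\imath=\tr(D^\imath(x)y)$.

\begin{alphatheorem}[Theorem \ref{thm:char}]\label{thmB}
The basis $\tC^\imath$ is almost orthonormal, and
\[
\pm\tC^\imath=\{y\in\tUi_\cZ\mid \ov y=y,\ \langle y,y\rangle_\imath\in1+v^{-1}\Z[v^{-1}]\}.
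\]
\end{alphatheorem}

This is modelled on the Kashiwara--Lusztig description of the canonical basis \cite[14.2]{Lus93}. Our form is a periodic analogue of the one used by Kashiwara, Kim, Oh and Park \cite{KKOP} for bosonic extensions. It was also suggested by the link between short star products and twisted traces \cite{ES20}, and by the positive twisted traces of Schur quantization \cite{GT24}.

\begin{alphatheorem}[Theorem \ref{thm:braid}]\label{thmC}
The basis $\tC^\imath$ is permuted by $\Br(W_\bullet)\rtimes\Br(W^\circ)$, by the anti-involution $\sigma^\imath$, and by $\tau$.
\end{alphatheorem}

Here the generators of the braid group are normalized to commute with the bar involution. We show that they preserve $\tUi_\cZ$ and the form, so they permute the basis up to sign by Theorem~\ref{thmB}. The signs are then determined at $v=1$.

Theorem~\ref{thmB} also gives a way to recognize basis elements. Let $z_\lambda$ be the central element \eqref{eq:z} attached to the quantum trace of the simple module of highest weight $\lambda$.

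\begin{alphatheorem}[Theorem \ref{thm:center}]\label{thmD}
For every dominant weight $\lambda$, we have $(-1)^{\hgt(\lambda-w_0\lambda)}K_\lambda K'_{-w_0\lambda}z_\lambda\in\tC$.
\end{alphatheorem}

This establishes \cite[Conjecture 1.26]{BG17a}, which was proved there for $\mathfrak{sl}_2$.

The finite type hypothesis cannot simply be dropped: for Kac--Moody Drinfeld doubles, denominators appear and braid invariance fails \cite[\S1]{BG17a}. Nor can one expect positivity in all finite types. We show in \S\ref{sec:pos} that the positivity conjectures \cite[Conjecture 1.21]{BG17a} and \cite[Remark 4.11]{CLPRW} conflict with a known example of Yamane in type $G_2$. We do not know whether $\tC^\imath$ has positive structure constants for simply-laced diagrams with black nodes, or in type AIII$_{2r}$.
\vspace{2mm}

Section~\ref{sec:prelim} fixes notation, states the results we need on $\tC$, and introduces the form on $\tU$. Section~\ref{sec:letzter} transports the form and the integral structure to $\tUi$. The ibraid symmetries are studied in Section~\ref{sec:braid}. Theorems \ref{thmA}--\ref{thmC} are proved in Section~\ref{sec:dcb}, and Section~\ref{sec:double} treats Drinfeld doubles.

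\section{Quantum groups and iquantum groups}\label{sec:prelim}

In this section we recall the double canonical basis, prove that it is almost orthonormal, and fix our normalization of $\tUi$.

\subsection{Quantum groups}

Let $(c_{ij})_{i,j\in\I}$ be a Cartan matrix of finite type, with root lattice $Q$, positive cone $Q^+$, and form $(\alpha_i,\alpha_j)=d_ic_{ij}$. Put $v_i=v^{d_i}$. The $\Q(v^{\frac12})$-algebra $\tU$ is generated by $E_i,F_i$ and commuting invertible elements $K_i,K_i'$, subject to the quantum Serre relations and
\[
[E_i,F_j]=\delta_{ij}(v_i^{-1}-v_i)(K_i-K_i'),\quad K_ix=v^{(\alpha_i,\wt x)}xK_i,\quad K'_ix=v^{-(\alpha_i,\wt x)}xK'_i.
\]
It is graded by $Q\times Q$, with $E_i$ in bidegree $(\alpha_i,0)$, $F_i$ in $(0,\alpha_i)$, and $K_i,K_i'$ in $(\alpha_i,\alpha_i)$. An element of bidegree $(\mu_+,\mu_-)$ has weight $\wt=\mu_+-\mu_-$. A \emph{rescaling} is an automorphism given by a character of $Q\times Q$, possibly after extending scalars. The $K_i,K_i'$ are group-like, $\Delta(E_i)=E_i\otimes1+K_i\otimes E_i$ and $\Delta(F_i)=1\otimes F_i+F_i\otimes K_i'$. For $J\subset\I$ we use the notation $\tU_J$, $\U^\pm_J$, $Q_J$, and $w_J$ for the longest element; $w_0=w_\I$.

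Let $\cK$ be the group of monomials $\kappa=K_\gamma K'_\delta$, let $\tU^0$ be its span, and set
\[
\kappa\diamond x=v^{-\frac12(\gamma-\delta,\wt x)}\kappa x .
\]
The bar involution is the anti-automorphism that fixes the generators and inverts $v^{\frac12}$. It commutes with $\kappa\,\diamond$. The anti-involution $\sigma$ fixes $E_i,F_i$, the involution $\omega$ exchanges them, and both exchange $K_i$ and $K_i'$. We normalize Lusztig's symmetries $T''_{i,1}$ as in \cite{CLPRW}. Thus $T_i$ acts on $\cK$ by $s_i$, and
\begin{gather*}
T_i(E_i)=K_i'^{-1}\diamond F_i,\qquad T_i(F_i)=K_i^{-1}\diamond E_i,\\
T_i(X_j)=(v_i-v_i^{-1})^{c_{ij}}\sum_{r+s=-c_{ij}}(-1)^rv_i^{-r-\frac12c_{ij}}\frac{X_i^sX_jX_i^r}{[s]_{v_i}^![r]_{v_i}^!}\qquad(j\ne i,\ X=E,F).
\end{gather*}
The $T_i$ act on bidegrees by $(s_i,s_i)$, commute with bar and $\omega$, and satisfy $\sigma T_i\sigma=T_i^{-1}$. If $w\alpha_i=\alpha_j$, then $T_w(E_i)=E_j$.

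Let $\ff$ be Lusztig's algebra with generators $\theta_i$, and put $\vartheta_i=(v_i-v_i^{-1})\theta_i$. We write $|x|\in Q^+$ for the degree of $x\in\ff$, and $x\mapsto x^\pm$ for the isomorphisms $\ff\to\U^\pm$ with $\vartheta_i^+=E_i$, $\vartheta_i^-=F_i$. Let $\varphi$ be Lusztig's form, normalized by $\varphi(\vartheta_i,\theta_j)=\delta_{ij}$. The skew derivations $\lr i$ and $r_i$ are adjoint to left and right multiplication by $\vartheta_i$, and
\begin{equation}\label{eq:comm}
[E_i,x^-]=r_i(x)^-K_i'-K_i\,\lr i(x)^-,\qquad [F_i,x^+]=r_i(x)^+K_i-K_i'\,\lr i(x)^+ .
\end{equation}
Let $\bC^{\rm can}$ be the canonical basis and $\{g^*\}$ its $\varphi$-dual basis. With $\mathtt N(\mu)=\frac12(\mu,\mu)-\sum_i\mu_id_i$ for $\mu=\sum_i\mu_i\alpha_i$, the dual canonical basis is $\bC=\{v^{\mathtt N(|g|)/2}g^*\mid g\in\bC^{\rm can}\}$. Its $\cZ$-span $\ff_\cZ$ is an algebra. By \cite[14.2.3]{Lus93} and \cite[Theorem 3.11]{BG17a},
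\begin{equation}\label{eq:ortho-f}
v^{-\frac12(|b|,|b|)}\varphi(b,b')\in\delta_{b,b'}+v^{-1}\Z[v^{-1}]\qquad(b,b'\in\bC).
\end{equation}
For a reduced word $\mathbf i$, let $X(\mathbf i)\subset\ff_\cZ$ be the set of root vectors $x$ with $x^+=T_{i_1}\cdots T_{i_{k-1}}(E_{i_k})$. If $\mathbf i$ represents $w_0$, the ordered monomials in $X(\mathbf i)$, rescaled by powers of $v^{\frac12}$, form a $\cZ$-basis of $\ff_\cZ$. The transition matrix to $\bC$ is unitriangular for a partial order on these monomials \cite{BG17b}.

\subsection{The double canonical basis}

Let $\tB$ be the Hopf algebra generated by $\ff$ and commuting group-like elements $h_i^{\pm1}$, with $h_i\vartheta_j=v^{(\alpha_i,\alpha_j)}\vartheta_jh_i$ and $\Delta(\vartheta_i)=\vartheta_i\otimes1+h_i\otimes\vartheta_i$. Extend $\varphi$ to a Hopf pairing by $\varphi(h_i,h_j)=v^{(\alpha_i,\alpha_j)}$. By \cite[Lemma 2.11]{CLPRW}, $\tU$ is the space $\tB\otimes\tB$ with the product
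\begin{equation}\label{eq:ihopf}
(a\otimes b)(c\otimes d)=\sum\varphi(a_{(1)},d_{(2)})\varphi(c_{(2)},b_{(1)})\,a_{(2)}c_{(1)}\otimes b_{(2)}d_{(1)}.
\end{equation}
Here $x^+=x\otimes1$, $x^-=1\otimes x$, $K_i=h_i\otimes1$, $K_i'=1\otimes h_i$, and $\omega$ is the flip. We have $\tU=\tU^0\oplus\cN$, where $\cN$ is spanned by the $\kappa\diamond(x\otimes y)$ with $x,y\in\ff$ and $|x|+|y|\neq0$.

\begin{theorem}[{\cite{BG17a}, \cite[Theorems A--D, Lemma 4.9]{CLPRW}}]\label{thm:known}
For $b_\pm\in\bC$ there is a unique bar-invariant element
\[
C_{b_+,b_-}\in b_+\otimes b_-+\sum v^{-1}\Z[v^{-1}]\,K_\gamma K'_\delta\diamond(b'_+\otimes b'_-),
\]
where $b'_\pm\in\bC$, where $\gamma,\delta\in Q^+$ are not both zero, and all terms have the same bidegree. The set $\tC=\{\kappa\diamond C_{b_+,b_-}\}$ is a $\cZ$-basis of the algebra $\tU_\cZ=\ff_\cZ^+\,\cZ[\cK]\,\ff_\cZ^-$. The maps $T_i$, $\sigma$, $\omega$ and the diagram automorphisms permute $\tC$ and preserve $\cN$.
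\end{theorem}

The stability of $\cN$ under $T_i$ and $\sigma$ is the diagonal case of \cite[Theorem A(iii), Lemma 4.9]{CLPRW}.

\subsection{A bilinear form on $\tU$}

Define a linear functional $\tr$ on $\tU$ by $\tr(\kappa)=\delta_{\kappa,1}$ and $\tr(\cN)=0$. It vanishes outside bidegree $(0,0)$, and it is invariant under the maps in Theorem~\ref{thm:known}. By \eqref{eq:ihopf},
\begin{equation}\label{eq:cartan}
(y\otimes x)(x'\otimes y')\equiv v^{-(|x|,|y|)}\varphi(x,x')\varphi(y,y')K_{|x|}K'_{|y|}\pmod{\cN}.
\end{equation}

Suppose $\phi$ is an automorphism and $K_{\gamma(x)}K'_{\delta(x)}$ depends additively on the bidegree of $x$. Then $x\mapsto K_{\gamma(x)}K'_{\delta(x)}\diamond\phi(x)$ is multiplicative provided that
\begin{equation}\label{eq:twist}
(\gamma(x)-\delta(x),\wt\phi(y))\ \text{ is symmetric in $x$ and $y$.}
\end{equation}
In particular we obtain an automorphism
\[
D(x)=(K_{\mu_+}K'_{\mu_-})^{-1}\diamond\omega(x)\qquad(x\text{ of bidegree }(\mu_+,\mu_-)).
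\]
It negates bidegrees, inverts $\cK$, and sends $E_i\mapsto K_i^{-1}\diamond F_i$, $F_i\mapsto K_i'^{-1}\diamond E_i$. Define the involution $\tau_J$ of $J$ by $w_J\alpha_j=-\alpha_{\tau_Jj}$. Comparing on generators gives
\begin{equation}\label{eq:TwJ}
T_{w_J}^{-1}=D\circ\tau_J\quad\text{on }\tU_J .
\end{equation}
Set $\langle x,y\rangle=\tr(D(x)y)$.

\begin{proposition}\label{prop:ortho}
For $c,c'\in\tC$ we have $\langle c,c'\rangle\in\delta_{c,c'}+v^{-1}\Z[v^{-1}]$.
\end{proposition}

\begin{proof}
We have $D(\kappa\diamond z)=\kappa^{-1}\diamond D(z)$, and $(\kappa^{-1}\diamond z)(\kappa\diamond z')=zz'$ when $\wt z+\wt z'=0$. Also $D(x\otimes y)=v^{-\frac12(|x|-|y|,|x|-|y|)}(K_{|x|}K'_{|y|})^{-1}(y\otimes x)$. Hence \eqref{eq:cartan} gives
\[
\langle\kappa\diamond(x\otimes y),\kappa'\diamond(x'\otimes y')\rangle=\delta_{\kappa,\kappa'}\,v^{-\frac12(|x|,|x|)-\frac12(|y|,|y|)}\varphi(x,x')\varphi(y,y').
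\]
Now apply \eqref{eq:ortho-f} and Theorem~\ref{thm:known}.
\end{proof}

\subsection{iQuantum groups}

Fix a Satake diagram $(\I=\bI\sqcup\wI,\tau)$; see \cite{WZ23}. Let $\bw=w_{\bI}$ and $\theta=-\bw\tau$. The involution $\theta$ fixes $Q_{\bI}$ pointwise, and $(1-\theta)\alpha_i=(1-\theta)\alpha_{\tau i}$. Let $\bL$ be the algebra generated by $\tU_{\bI}$ and the elements $\tk_i^{\pm1}$, where $\tk_i=K_iK'_{\tau i}$ for $i\in\wI$. The universal iquantum group $\tUi$ is generated by $\bL$ and
\[
B_i=F_i+K_i'\diamond T_{\bw}(E_{\tau i})\qquad(i\in\wI).
\]
Put $B_j=F_j$ for $j\in\bI$. This algebra differs from those of \cite{WZ23,CLPRW} by a rescaling, chosen so that the bar involution of $\tU$ fixes each $B_i$. For $\bI=\emptyset$, our $\tk_i$ corresponds to the element $\mathbb K_i$ of \cite{CLPRW}.

Call $J\subset\I$ \emph{admissible} if $\tau J=J\supset\bI$. Then $J$ is again a Satake diagram, $\tau_J$ preserves $\bI$ and commutes with $\tau$, and $w_J$ commutes with $\theta$; cf.\ \cite{BK19,WZ23}. Let $\tUi_J$ be generated by $\bL$ and the $B_j$ with $j\in J$. It is a right coideal subalgebra. By \cite[Theorem A]{WZ23} there is a unique formal sum $\Upsilon_J=\sum_\mu\Upsilon^\mu$, with $\Upsilon^\mu\in\U^+_J$ of weight $\mu$ and $\Upsilon^0=1$, such that
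\begin{equation}\label{eq:K}
B_j\Upsilon_J=\Upsilon_J\,\sigma(B_j)\quad(j\in J),\qquad x\Upsilon_J=\Upsilon_Jx\quad(x\in\bL).
\end{equation}
The second relation forces $\theta\mu=-\mu$ whenever $\Upsilon^\mu\ne0$. Products involving $\Upsilon_J$ are taken in the completion of $\tU$ consisting of sums whose weights lie in finitely many translates of $Q^+$.

\section{The Letzter map}\label{sec:letzter}

In this section we show that the Letzter map is an isometry, and that it is an isomorphism over $\cZ$.

\subsection{A lift of $\theta$}

Let $\tU^{\rm ev}$ be the sum of the components of $\tU$ with $(1+\theta)\mu_+\in2Q$. This subalgebra contains $\tUi$ and all the $F_i$. It is stable under $\sigma$, $D$, the $T_j$ with $j\in\bI$, and the $T_{w_J}$ with $J$ admissible. For $x\in\tU^{\rm ev}$ of bidegree $(\mu_+,\mu_-)$ put
\[
\nu=\mu_--\tfrac12(1+\theta)\mu_+,\qquad D^\imath(x)=(K_{-\theta\nu}K'_\nu)^{-1}\diamond T_{\bw}\tau(x),\qquad\Theta=D^\imath D^{-1}.
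\]
The map $\Theta$ acts on weights by $\theta$. It is a version of Letzter's quantum involution \cite{Let99}.

\begin{lemma}\label{lem:Theta}
Let $J$ be admissible.
\begin{enumerate}
\item $D$ and $D^\imath$ are commuting automorphisms of $\tU^{\rm ev}$ that preserve $\tr$ and $\tU^{\rm ev}\cap\tU_\cZ$. They commute with bar, $\tau$, $T_{w_J}$ and $T_j$ $(j\in\bI)$, and conjugation by $\sigma$ inverts them.
\item $\Theta$ is the identity on $\bL$, and $B_i=F_i+\Theta(F_i)$ for $i\in\wI$. The anti-involution $\sigma^\imath=\Theta\sigma$ fixes each $B_i$.
\item $\tUi_J$ is stable under bar, $\tau$, $\sigma^\imath$, $(D^\imath)^{\pm1}$ and $T_j^{\pm1}$ $(j\in\bI)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $D^\imath$ the pairing in \eqref{eq:twist} is $((1+\theta)\wt x,\wt y)$, which is symmetric. Both $D$ and $D^\imath$ negate $\nu$. The automorphisms $\tau$, $T_j$, $T_{w_J}$ commute with $\omega$ and with $T_{\bw}\tau$, and they act on $\nu$ through maps that commute with $\theta$. The commutation relations follow, and those with $\sigma$ follow from $\sigma T_i\sigma=T_i^{-1}$. In bidegree $(0,0)$ the two maps are $\omega$ and $T_{\bw}\tau$, so they preserve $\tr$. Integrality follows from Theorem~\ref{thm:known}.

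(2) For $j\in\bI$, formula \eqref{eq:TwJ} gives $T_{\bw}\tau(E_j)=K_j'^{-1}\diamond F_j$ and $T_{\bw}\tau(F_j)=K_j^{-1}\diamond E_j$. As $\nu=-\alpha_j$ and $\nu=\alpha_j$ respectively, $D^\imath=D$ on $E_j$ and $F_j$. If $K_\gamma K'_\delta\in\bL$, then $\nu=(1-\theta)\gamma=(1-\theta)\delta$, and $D^\imath$ inverts $K_\gamma K'_\delta$. So $\Theta$ is the identity on $\bL$. For $i\in\wI$, the element $D^{-1}(F_i)=K_i^{-1}\diamond E_i$ has $\nu=-\alpha_i$, whence $\Theta(F_i)=K_i'\diamond T_{\bw}(E_{\tau i})$. By (1), $\sigma^\imath$ is an involution. It therefore exchanges $F_i$ and $\Theta(F_i)$.

(3) The claim for $\sigma^\imath$ follows from (2). The algebra $\tUi_J$ is generated by $\bL$ and $(1+\Theta)(M)$, where $M=\sum_{i\in J\cap\wI}\bL F_i\bL$. The other maps preserve $\bL$ and $M$ and commute with $\Theta$.
\end{proof}

Thus $\sigma(\tUi_J)=\Theta^{-1}(\tUi_J)$, and \eqref{eq:K} becomes
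\begin{equation}\label{eq:KTheta}
\Upsilon_J\,y\,\Upsilon_J^{-1}=\Theta(y)\qquad(y\in\sigma(\tUi_J)).
\end{equation}
For $j\in\bI$, the element $\Upsilon^\mu$ commutes with $F_j$, so $T_j(\Upsilon^\mu)\in\U^+_J$ by \eqref{eq:comm} and \cite[38.1.6]{Lus93}. By uniqueness, $\Upsilon_J$ is then fixed by $T_j$, $\tau$ and $\tau_J$, and $\ov{\Upsilon_J}=\Upsilon_J^{-1}$. Since $\nu=0$ on $\Upsilon^\mu$, it is also fixed by $D^\imath$.

\subsection{Projections}

For $\mu\in Q$, let $\mu^\circ$ be obtained by deleting the black coordinates. The \emph{level} of an element of weight $\mu$ is $\hgt\mu^\circ$. Put
\[
e(K_\gamma K'_\delta)=\delta^\circ-\tau\gamma^\circ,\qquad\Gamma=\ker e=\cK\cap\bL .
\]
A \emph{term} is an element $x^+\kappa y^-$ with $\kappa\in\cK$ and $x,y\in\ff$ homogeneous. For admissible $J$, let $\psi_J$ be the projection of $\tU$ that fixes the terms with $|x|,e(\kappa)\in Q_J$ and kills the other terms.

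Decompose $\tU$ according to the classes of $|x|$, $e(\kappa)$ and $|y|$ modulo $Q_J$. By \eqref{eq:comm} and the formulas for $T_j$, each summand is a bimodule over $\tU_J$ and $\Gamma$, and is stable under $T_j^{\pm1}$ for $j\in J$. Hence $\psi_J$ is a bimodule map that commutes with these $T_j$. It also commutes with $\tau$.

Put $\psi=\psi_{\bI}$, so that $\psi\psi_J=\psi$. The image $\bP$ of $\psi$ is the algebra generated by $\bL$ and the $F_i$. Let $\bP_n$ be its component of level $-n$, and $\bP_{<n}=\bigoplus_{m<n}\bP_m$. By Theorem~\ref{thm:known},
\[
\tC_\bP=\tC\cap\bP=\{\kappa\diamond C_{b_+,b_-}\mid\kappa\in\Gamma,\ |b_+|\in Q_{\bI}\}
\]
is a $\cZ$-basis of $\bP_\cZ=\bP\cap\tU_\cZ$.

Let $\cU\supset\tUi$ be the algebra generated by $\bL$ and the elements $F_i$, $E_{\tau i}K_i'$, $K_i'$ for $i\in\wI$. By \eqref{eq:comm}, $\cU$ is spanned by the terms with $e(\kappa)\ge\tau|x|^\circ$, and right multiplication by its generators never decreases $e(\kappa)$. Likewise $\sigma(\cU)$ is spanned by the terms with $e(\kappa)\le-|x|^\circ$. Hence $\cU\cap\sigma(\cU)=\bP$, and $\cU\cap\ker\psi$ is a right ideal of $\cU$. By \eqref{eq:cartan}, a term with nonzero trace has $\kappa=K'^{-1}_{|x|}$, and for a term in $\cU$ this forces $|x|^\circ=0$. Therefore
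\begin{equation}\label{eq:psi}
\psi(yz)=\psi(\psi(y)z),\qquad\tr(y)=\tr(\psi(y))\qquad(y,z\in\cU).
\end{equation}

Let $\bP^J$ be the algebra generated by $\tUi_J$ and the $F_k$ with $k\notin J$. Thus $\bP^{\bI}=\bP$ and $\bP^\I=\tUi$. Since $\Upsilon_J$ commutes with these $F_k$, we have $\Upsilon_J^{-1}\bP^J\Upsilon_J=\sigma(\bP^J)$.

\begin{lemma}\label{lem:letzter}
We have $\bP^J=\{y\in\cU\mid\Upsilon_J^{-1}y\Upsilon_J\in\sigma(\cU)\}$, and $\psi:\bP^J\to\bP$ is bijective.
\end{lemma}

\begin{proof}
The right-hand side contains $\bP^J$. Let $y\neq0$ belong to it, and take a weight component of $y$ whose weight has minimal height. This is also a component of $\Upsilon_J^{-1}y\Upsilon_J$, so it lies in $\cU\cap\sigma(\cU)=\bP$. Hence $\psi(y)\ne0$.

It remains to show that $\psi(\bP^J)=\bP$. Let $u\in\bP_n$ be a product of elements of $\bL$ and white generators $F_i$. Replacing $F_j$ by $B_j$ for $j\in J$ gives $\hat u\in\bP^J$ with $\psi(\hat u)\in u+\bP_{<n}$. Now use induction on $n$.
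\end{proof}

For $J=\I$ this bijection is the Letzter map; cf.\ \cite{Let19,KY21}. Let $\iota:\bP\to\tUi$ be its inverse. It is an $\bL$-bimodule map that commutes with $\tau$, $D^\imath$ and the $T_j$ for $j\in\bI$. For $\bI=\emptyset$, its restriction to $\U^-$ is the embedding $\iota$ of \cite{CLPRW}, by \cite[Lemma 3.2]{CLPRW}.

The induction above shows that, for $u\in\bP_n$, the levels of $\iota(u)$ lie in $[-n,n]$. The component of level $-n$ is $u$, and the component of level $n$ is $\Theta(u)$. Consequently, for $u'\in\bP_m$,
\begin{equation}\label{eq:lead}
\iota(u)\iota(u')\in\iota(uu'+\bP_{<n+m}),\quad\ov{\iota(u)}\in\iota(\ov u+\bP_{<n}),\quad\sigma^\imath\iota(u)\in\iota(\sigma u+\bP_{<n}).
\end{equation}

\subsection{A bilinear form on $\tUi$}

We use the following theorem of Kolb and Yakimov.

\begin{theorem}[{\cite[Theorem B]{KY26}}]\label{thm:short}
For $u\in\bP_m$ and $u'\in\bP_n$, we have $\psi(\iota(u)\iota(u'))\in\bigoplus_{k\ge|m-n|}\bP_k$.
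\end{theorem}

The statement in \cite{KY26} concerns $\U=\tU/(K_iK_i'-1)$, and the projection along a left ideal instead of a right ideal. It transfers as follows. The algebra $\tUi$ is graded by $\mu_-$, and $\tU\to\U$ is injective on each component of this grading. The two projections are conjugate under the bar involution, which preserves $\tUi$ and each $\bP_n$.

Define $\langle x,y\rangle_\imath=\tr(D^\imath(x)y)$ for $x,y\in\tUi$.

\begin{proposition}\label{prop:isometry}
For $u,u'\in\bP$ we have $\langle\iota(u),\iota(u')\rangle_\imath=\langle u,u'\rangle$.
\end{proposition}

\begin{proof}
Let $u\in\bP_m$ and $u'\in\bP_n$. Then $D^\imath\iota(u)=\iota(D^\imath u)$ with $D^\imath u\in\bP_m$. Recall that $\tr$ vanishes in nonzero levels. If $m\ne n$, both sides are zero, the left one by \eqref{eq:psi} and Theorem~\ref{thm:short}. If $m=n$, then \eqref{eq:psi} shows that the left side is
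\[
\tr\big(D^\imath(u)\,\iota(u')\big)=\tr\big(D^\imath(u)\,\Theta(u')\big)=\tr\Theta\big(D(u)u'\big)=\langle u,u'\rangle .\qedhere
\]
\end{proof}

\subsection{Integral form on $\tUi$}

\begin{lemma}\label{lem:central}
Let $x$ be $T_w(E_k)$ or $T_w(F_k)$, of bidegree $(\lambda_+,\lambda_-)$, and let $z\in\tU_\cZ$ have bidegree $(\mu_+,\mu_-)$. Then
\[
xz-v^{(\lambda_+,\mu_+)+(\lambda_-,\mu_-)}zx\in(v_k-v_k^{-1})\tU_\cZ .
\]
\end{lemma}

\begin{proof}
Applying $T_w^{-1}$ and $\omega$, we may assume $x=F_k$. The assertion is multiplicative in $z$, and it is clear for $z\in\cK$. The maps $r_k$ and $\lr k$ send $\ff_\cZ$ into $(v_k-v_k^{-1})\ff_\cZ$, because multiplication by $\theta_k$ preserves Lusztig's integral form. So the assertion holds for $z\in\ff_\cZ^+$ by \eqref{eq:comm}.

For $z\in\ff_\cZ^-$, it is dual to the congruence $\lr k(u)\equiv v^{(\alpha_k,|u|)}r_k(u)$ modulo $v_k^2-1$ on Lusztig's integral form. Modulo $v_k^2-1$, the two sides obey the same Leibniz rule and agree on divided powers.
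\end{proof}

\begin{proposition}\label{prop:integral}
The algebra $\tUi_\cZ=\tUi\cap\tU_\cZ$ equals $\iota(\bP_\cZ)$.
\end{proposition}

\begin{proof}
Clearly $\psi(\tUi_\cZ)\subset\bP_\cZ$. Let $G$ be spanned by the homogeneous $x\in\ff_\cZ$ for which some $y\in\tUi_\cZ$ satisfies $\psi(y)\in x^-+\bP_{<n}$, where $n=\hgt|x|^\circ$. Since $\bP_\cZ=(\bL\cap\tU_\cZ)\ff^-_\cZ$, induction on $n$ reduces us to showing that $G=\ff_\cZ$. By \eqref{eq:lead}, $G$ is a subalgebra, and it contains every $\vartheta_j$.

We claim that $G$ is stable under the operators
\[
\nabla_j(x)=\frac{\vartheta_jx-v^{(\alpha_j,|x|)}x\vartheta_j}{v_j-v_j^{-1}}\qquad(j\in\I).
\]
We may take $y$ homogeneous with $\mu_-=|x|$. It suffices to show that $B_jy-v^{(\alpha_j,|x|)}yB_j$ lies in $(v_j-v_j^{-1})\tU_\cZ$. For the summand $F_j$ of $B_j$ this is Lemma~\ref{lem:central}. For the summand $K_j'\diamond T_{\bw}(E_{\tau j})$, the lemma gives the exponent $(\alpha_j,\mu_-)-(\alpha_j,(1+\theta)\mu_+)$ on each component of $y$. The second number lies in $2d_j\Z$ because $y\in\tU^{\rm ev}$. The claim follows.

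We now argue by induction on the height of the degree. A PBW monomial other than a root vector is a product of elements of smaller height. So it is enough to find, for each nonsimple positive root $\beta$, one root vector of degree $\beta$ in $G$.

Suppose first that $\beta$ is not in a component of type $G_2$. Choose $j$ with $(\beta,\alpha_j)>0$. The roots in the plane spanned by $\beta$ and $\alpha_j$ form a parabolic subsystem of type $A_2$ or $B_2$, in which $\alpha_j$ is simple. Hence its simple roots are $w\alpha_k=\alpha_j$ and $w\alpha_l$, for some $k,l\in\I$ and some $w$ in the Weyl group. In these two types, $(\beta,\alpha_j)>0$ forces $\beta=ws_k\alpha_l$. So $T_wT_k(\vartheta_l)$ is a root vector of degree $\beta$, where we identify $\ff$ with $\U^+$. The formula for $T_k$ gives
\[
T_k(\vartheta_l)=v_k^{\frac12}\nabla_k(\vartheta_l)\ \text{ if }c_{kl}=-1,\qquad T_k(\vartheta_l)=\nabla_k\big(T_l^{-1}(\vartheta_k)\big)\ \text{ if }c_{kl}=-2 .
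\]
Since $T_w(\vartheta_k)=\vartheta_j$, the root vector is a unit multiple of $\nabla_j(x)$, with $x=T_w(\vartheta_l)$ or $x=T_wT_l^{-1}(\vartheta_k)$. This $x$ lies in $\ff_\cZ$ and has smaller height, so we are done.

A $\tau$-orbit of components of type $G_2$ is either entirely black or entirely white. In the first case there is nothing to prove. In the second we use the formula $\iota(x^-)=\sum\chi(x_{(2)})\,\tau(x_{(3)})\otimes x_{(1)}$ of \cite[Lemma 2.13]{CLPRW}, valid up to a rescaling by units of $\cZ$. Here $\chi$ is the functional on $\tB$ with $\chi(1)=1$, $\chi(\vartheta_i)=0$, $\chi(h_i)=\varphi(h_i,h_{\tau i})$ and
\[
\chi(ab)=\sum\chi(a_{(1)})\chi(b_{(2)})\varphi(\tau a_{(2)},b_{(1)}).
\]
By this recursion, $\chi$ vanishes in degrees outside $(1+\tau)Q$, and no root of these components lies in $(1+\tau)Q$. So $\chi$ kills the root vectors. As $\Delta$ and $\varphi$ are integral, the recursion then gives $\chi(\ff_\cZ)\subset\cZ$. Hence $\iota(x^-)\in\tU_\cZ$ for all $x\in\ff_\cZ$ supported on these components.
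\end{proof}

\section{$\mathrm i$Braid group symmetries via the Letzter map}\label{sec:braid}

In this section we show that the ibraid symmetries preserve the integral form and the bilinear form. The intertwining formula defining them is due to Wang and Zhang \cite{WZ23}. We include a proof that it gives automorphisms of $\tUi$ in our normalization, because the same argument yields the formulas we need.

Fix an admissible $J$. Write $T=T_{w_J}$ and $\Upsilon=\Upsilon_J$, and define
\[
\bS(x)=\bS_J(x)=\Upsilon\,T^{-1}(x)\,\Upsilon^{-1}.
\]
This is an injective homomorphism from $\tU$ to its completion, and it commutes with $\psi_J$.

\subsection{The subalgebra $\cR$}

Let $\cR=\U^-\cap T(\U^-)$, so that $T^{-1}(\cR)=\sigma(\cR)$. By the PBW basis, $\ff^-_\cZ$ is generated by its intersections with $\U_J^-$ and with $\cR$. Put $\ad(u)x=\sum S(u_{(1)})xu_{(2)}$, where $S$ is the antipode. The algebra $\cR$ is generated by the $\ad(\tU_J)$-stable spaces $V_k=\ad(\U_J^-)F_k$ with $k\notin J$; see \cite[\S2]{KY21}. As $\ad(E_j)x=K_j^{-1}[x,E_j]$, applying $\sigma$ gives
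\begin{equation}\label{eq:R}
[E_j,\sigma(\cR)]\subset K_j'\,\sigma(\cR)\qquad(j\in J).
\end{equation}

\begin{lemma}\label{lem:R}
We have $\cR\subset\bP^J$.
\end{lemma}

\begin{proof}
For $j\in J$, the coideal property gives $\Delta(B_j)\in1\otimes F_j+\tUi_J\otimes\U_J^+\tU^0$. For $x\in V_k$, the identity $xB_j=\sum(B_j)_{(1)}\ad((B_j)_{(2)})x$ therefore shows that
\[
\ad(F_j)x\in xB_j+\tUi_J\cdot\ad(\U_J^+\tU^0)x .
\]
Starting from $F_k$, we obtain $V_k\subset\bP^J$ by descending induction on weights.
\end{proof}

\subsection{The action of $\bS$}

\begin{theorem}\label{thm:S}
\begin{enumerate}
\item $\bS$ restricts to an automorphism of $\tUi_J$, on which it equals $\Theta T^{-1}$. For $u\in\U_J^-$ we have $\bS\iota(u)=\iota(D^\imath\tau_Ju)$.
\item $\bS$ restricts to automorphisms of $\tUi$ and of $\bP^J$, which are intertwined by the bijection $\psi_J:\tUi\to\bP^J$.
\item For $x\in\cR$ we have $\bS\iota(x)=\iota(T^{-1}x)$.
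\end{enumerate}
\end{theorem}

\begin{proof}
(1) We have $T^{-1}(\bL)=\bL$. By \eqref{eq:TwJ}, $T^{-1}(B_j)=\Theta^{-1}D^\imath(B_{\tau_Jj})$ for $j\in J$. So $T^{-1}(\tUi_J)=\Theta^{-1}(\tUi_J)=\sigma(\tUi_J)$, and the first assertion follows from \eqref{eq:KTheta}. For $u\in\U_J^-$, the element $\iota(u)$ lies in $\tU_J$, where $\Theta T^{-1}=D^\imath\tau_J$. Both $D^\imath$ and $\tau_J$ commute with $\iota$ there.

(2) Let $k\notin J$ and $x=T(F_k)\in\cR$, so that $T^{-1}(F_k)=\sigma(x)$. We have $\Theta^{-1}T(\Upsilon)=(D^\imath)^{-1}\tau_J(\Upsilon)=\Upsilon$, which commutes with $F_k$. Hence $\Upsilon$ commutes with $T^{-1}\Theta(F_k)=\Theta\sigma(x)$, and
\[
\bS(B_k)=\Upsilon\sigma(x)\Upsilon^{-1}+\Theta\sigma(x).
\]
By Lemma~\ref{lem:R} and a comparison of weights, $x=\sum_sp_sF_kq_s$ with $p_s,q_s\in\tUi_J$. By \eqref{eq:KTheta},
\[
\bS(B_k)=\sum_s\sigma^\imath(q_s)\big(F_k+\Theta(F_k)\big)\sigma^\imath(p_s)=\sum_s\sigma^\imath(q_s)B_k\,\sigma^\imath(p_s).
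\]
Together with (1), this gives $\bS(\tUi)\subset\tUi$.

The algebra $\bP^J$ is generated by $\tUi_J$ and $\cR$. So $T^{-1}(\bP^J)=\sigma(\bP^J)$, and $\bS(\bP^J)=\bP^J$.

Next, $\psi_J(\cU)$ is generated by $\bL$, all the $F_i$, and the elements $E_{\tau j}K_j'$, $K_j'$ for $j\in J\cap\wI$. The map $T^{-1}$ sends each of these into $\sigma(\cU)$. Indeed, $T^{-1}(F_k)\in\U^-$ for $k\notin J$, and by \eqref{eq:TwJ} the elements $F_j$, $E_{\tau j}K_j'$, $K_j'$ go to multiples of $K_l'^{-1}E_l$, $\tk_{\tau l}^{-1}F_{\tau l}$, $K_l'^{-1}$, where $l=\tau_Jj$.

Now let $y\in\tUi$ and $z=\psi_J(y)$. Then $\bS(z)=\psi_J(\bS y)\in\cU$, and $\Upsilon^{-1}\bS(z)\Upsilon=T^{-1}(z)\in\sigma(\cU)$. By Lemma~\ref{lem:letzter}, $\bS(z)\in\bP^J$, hence $z\in\bP^J$. Since $\psi\psi_J=\psi$, and $\psi$ maps both $\tUi$ and $\bP^J$ bijectively onto $\bP$, the map $\psi_J:\tUi\to\bP^J$ is bijective. It intertwines the two actions of $\bS$, so $\bS(\tUi)=\tUi$.

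(3) We have $x\in\bP^J$ and $\psi(x)=x$, so $\psi_J\iota(x)=x$. Put $x'=T^{-1}(x)\in\sigma(\cR)$. Then $\psi\bS\iota(x)=\psi(\Upsilon x'\Upsilon^{-1})$. By \eqref{eq:R}, the component of $\Upsilon x'\Upsilon^{-1}$ of weight $\wt x'+\mu$ is a sum of terms $u^+K'_\delta y^-$ with $|u|+\delta=\mu$, and it vanishes unless $\theta\mu=-\mu$. Such a term survives $\psi$ only if $\mu\in Q_{\bI}$, which forces $\mu=0$. Thus $\psi\bS\iota(x)=x'$.
\end{proof}

Part (3) extends \cite[Theorem A(i)]{CLPRW} to diagrams with black nodes.

\begin{proposition}\label{prop:Sform}
The automorphism $\bS$ of $\tUi$ commutes with bar, preserves $\langle\cdot,\cdot\rangle_\imath$, and maps $\tUi_\cZ$ into itself.
\end{proposition}

\begin{proof}
Since $\ov\Upsilon=\Upsilon^{-1}$ and $D^\imath(\Upsilon)=\Upsilon$, the map $\bS$ commutes with bar and with $D^\imath$. For the form, it remains to see that $\bS$ preserves $\tr$ on $\tUi$. By \eqref{eq:psi} and Theorem~\ref{thm:S}(2), we may check this on $\bP^J$. Grade $\bP^J$ by the number of factors $F_k$ with $k\notin J$. This grading is preserved by $\bS$, and $\tr$ vanishes in positive degrees. In degree zero $\bS=\Theta T^{-1}$, which preserves $\tr$.

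By Proposition~\ref{prop:integral} and \eqref{eq:lead}, the algebra $\tUi_\cZ$ is generated by $\tUi_J\cap\tU_\cZ$ and $\iota(\cR\cap\tU_\cZ)$. Both are mapped into $\tUi_\cZ$, by parts (1) and (3) of Theorem~\ref{thm:S}.
\end{proof}

For $i\in\wI$, take $J=\bI\cup\{i,\tau i\}$ and $\mathbf r_i=w_J\bw$. Define $\bT_i$ by $\bT_i^{-1}=\bS_J\circ T_{\bw}$. Then
\begin{equation}\label{eq:Ti}
\bT_i^{-1}(x)\,\Upsilon_J=\Upsilon_J\,T_{\mathbf r_i}^{-1}(x)\qquad(x\in\tUi).
\end{equation}
The symmetry $\widetilde{\bT}'_{i,-1}$ of \cite[Theorem B]{WZ23} is defined by the same identity, with $T_{\mathbf r_i}^{-1}$ composed with a rescaling. So it agrees with $\bT_i^{-1}$ up to a rescaling that preserves $\tUi$.

\section{Dual canonical bases for iquantum groups}\label{sec:dcb}

In this section we prove Theorems \ref{thmA}--\ref{thmC}.

\subsection{Construction and characterization}

\begin{theorem}\label{thm:basis}
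For $c\in\tC_\bP$ there is a unique bar-invariant element $C^\imath_c\in\iota(c)+\sum_{c'\in\tC_\bP}v^{-1}\Z[v^{-1}]\,\iota(c')$. If $c\in\bP_n$, then only elements $c'\in\bP_{<n}$ occur. The set $\tC^\imath=\{C^\imath_c\}$ is a $\cZ$-basis of $\tUi_\cZ$, and $C^\imath_{\kappa\diamond c}=\kappa\diamond C^\imath_c$ for $\kappa\in\Gamma$.
\end{theorem}

\begin{proof}
The algebra $\tUi_\cZ$ is bar-stable. By Proposition~\ref{prop:integral} and \eqref{eq:lead}, $\ov{\iota(c)}-\iota(c)$ is a $\cZ$-combination of the $\iota(c')$ with $c'\in\bP_{<n}$.

We check that the coefficients lie in $\Q(v)$. Let $\mathsf M$ be the $\Q(v)$-span of $\tC$. In bidegree $(\mu_+,\mu_-)$, it is $v^{(\mathtt N(\mu_+)+\mathtt N(\mu_-))/2}$ times the corresponding component of the $\Q(v)$-algebra generated by the $E_i$, $F_i$ and $\cK$. Hence $\mathsf M$ is stable under $\psi$ and bar. Moreover, a product of elements of $\mathsf M$ of bidegrees $(\lambda_+,\lambda_-)$ and $(\mu_+,\mu_-)$ lies in $v^{\frac12(\lambda_+,\mu_+)+\frac12(\lambda_-,\mu_-)}\mathsf M$.

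The two summands of $B_i$ lie in $\tC$, and their bidegrees differ by $((1-\theta)\alpha_i,0)$. On $\tU^{\rm ev}$ the number $((1-\theta)\alpha_i,\mu_+)$ is even. So every word in the generators of $\tUi$ lies in $\mathsf M$ or in $v^{\frac12}\mathsf M$. Since $\psi$ is injective on $\tUi$, it follows that $\iota(c)\in\mathsf M$, and hence $\psi(\ov{\iota(c)})\in\mathsf M$.

Now use induction on $n$. Write $\ov{\iota(c)}-\iota(c)=\sum f_{c'}C^\imath_{c'}$ with $c'\in\bP_{<n}$ and $f_{c'}\in\Z[v^{\pm1}]$. Then $\ov{f_{c'}}=-f_{c'}$, so $f_{c'}=p_{c'}-\ov{p_{c'}}$ with $p_{c'}\in v^{-1}\Z[v^{-1}]$. Take $C_c^\imath=\iota(c)+\sum p_{c'}C^\imath_{c'}$. A bar-invariant element of $\sum v^{-1}\Z[v^{-1}]\,\iota(c')$ is zero, as one sees from its component of lowest level. This gives uniqueness, and uniqueness gives the last formula.
\end{proof}

For $\bI=\emptyset$, uniqueness identifies $\tC^\imath$ with the basis of \cite[Theorem B]{CLPRW}.

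\begin{example}
Let $\I=\{1,2,3\}$ be of type $A_3$, with $\bI=\{1,3\}$ and $\tau=\mathrm{id}$. Then $\psi(B_2^2)=F_2^2+(1-v^{-2})\tk_2E_1E_3$, so
\[
C^\imath_{F_2^2}=B_2^2-\tk_2E_1E_3=\iota(F_2^2)-v^{-2}\tk_2E_1E_3 .
\]
\end{example}

\begin{theorem}\label{thm:char}
For $C,C'\in\tC^\imath$ we have $\langle C,C'\rangle_\imath\in\delta_{C,C'}+v^{-1}\Z[v^{-1}]$. Conversely, a bar-invariant $y\in\tUi_\cZ$ with $\langle y,y\rangle_\imath\in1+v^{-1}\Z[v^{-1}]$ lies in $\pm\tC^\imath$.
\end{theorem}

\begin{proof}
The first assertion follows from Propositions \ref{prop:ortho} and \ref{prop:isometry} and Theorem~\ref{thm:basis}. Write $y=\sum f_CC$ with $f_C\in\cZ$. Let $v^d$ be the highest power occurring in the $f_C$, and let $n_C$ be its coefficient in $f_C$. The leading term of $\langle y,y\rangle_\imath$ is $v^{2d}\sum n_C^2$. Hence $d=0$ and $\sum n_C^2=1$. Since each $f_C$ is bar-invariant, $f_C=n_C$.
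\end{proof}

The same consideration of leading terms shows that $\langle y,y\rangle_\imath\ne0$ for every $y\neq0$. For $\bI=\I$ we have $\tUi=\tU$ and $D^\imath=D$, so the theorem also characterizes $\pm\tC$.

\subsection{iBraid group symmetries}

\begin{theorem}\label{thm:braid}
The basis $\tC^\imath$ is permuted by $T_j$ $(j\in\bI)$, $\bT_i$ $(i\in\wI)$, $\tau$ and $\sigma^\imath$. The $T_j$ and $\bT_i$ define an action of $\Br(W_\bullet)\rtimes\Br(W^\circ)$.
\end{theorem}

\begin{proof}
The maps $T_j$ and $\tau$ permute $\tC_\bP$ and commute with $\iota$ and bar. So they permute $\tC^\imath$ by uniqueness.

The same argument applies to $\sigma^\imath$ once we know that $\sigma^\imath\iota=\iota\sigma$; cf.\ \cite[Theorem D]{KY26}. For $u\in\bP_n$, the element $z=\sigma^\imath\iota(u)-\iota(\sigma u)$ lies in $\iota(\bP_{<n})$ by \eqref{eq:lead}. By Theorem~\ref{thm:short}, both $\langle z,\iota(\sigma u)\rangle_\imath$ and $\langle z,\sigma^\imath\iota(u)\rangle_\imath=\tr(\iota(u)\,\sigma^\imath D^\imath z)$ vanish. So $\langle z,z\rangle_\imath=0$, and $z=0$.

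For $\bT_i$ it suffices to treat $\bS=\bS_J$. By Proposition~\ref{prop:Sform} and Theorem~\ref{thm:char}, $\bS$ permutes $\tC^\imath$ up to signs. To find the signs we pass to $A=\tUi_\cZ/(v^{\frac12}-1)$. This ring embeds in $\tU_\cZ/(v^{\frac12}-1)$, which is commutative by Lemma~\ref{lem:central}.

Let $\mathbf i$ and $\mathbf j$ be reduced words for $w_0$ and $\bw$. Let $\cM(\mathbf i,\mathbf j)\subset A$ consist of the products of an element of $\Gamma$ with a monomial in $X(\mathbf j)^+\cup\iota(X(\mathbf i)^-)$. Order these products first by the number of white letters, then by the total height of the root vectors, and then by the PBW orders. This partial order is well founded. By Theorems \ref{thm:known} and \ref{thm:basis}, \eqref{eq:lead}, and PBW unitriangularity, $\cM(\mathbf i,\mathbf j)$ is a $\Z$-basis of $A$, and there is a bijection $C\mapsto M_C$ from $\tC^\imath$ onto it such that
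\begin{equation}\label{eq:tri}
C\in M_C+\sum_{M<M_C}\Z M\quad\text{in }A.
\end{equation}

Take $\mathbf i=\mathbf p\,\mathbf j\,\mathbf s$, where $\mathbf p$ and $\mathbf s$ are reduced words for $w_J\bw$ and $w_Jw_0$. As $w_J\bw$ permutes the black simple roots,
\[
X(\mathbf i)=X(\mathbf p)\cup X(\mathbf j')\cup T X(\mathbf s)
\]
for some reduced word $\mathbf j'$ of $\bw$. We have $\bS(\Gamma)=\Gamma$. By Theorem~\ref{thm:S} and \eqref{eq:TwJ}, up to factors in $\Gamma$ the map $\bS$ induces bijections
\begin{align*}
X(\mathbf j)^+&\to X(\tau_J\mathbf j)^-,&\iota(X(\mathbf p)^-)&\to\iota(T_{\bw}X(\tau\tau_J\mathbf p)^-),\\
X(\mathbf j')^-&\to X(\tau_J\mathbf j')^+,&\iota(TX(\mathbf s)^-)&\to\iota(X(\mathbf s)^-).
\end{align*}
Now $X(\tau_J\mathbf j)\cup T_{\bw}X(\tau\tau_J\mathbf p)=X(\mathbf u)$, where $\mathbf u=(\tau_J\mathbf j)(\tau\tau_J\mathbf p)$ is a reduced word for $w_J$. The element $w_Jw_0$ maps the simple roots in $\tau_\I(J)$ onto those in $J$. Hence $X(\mathbf s)\cup X(\mathbf u)=X(\mathbf i')$ for a reduced word $\mathbf i'$ of $w_0$. Therefore $\bS$ maps $\cM=\cM(\mathbf i,\mathbf j)$ bijectively onto $\cM'=\cM(\mathbf i',\tau_J\mathbf j')$.

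Suppose $\bS(C)=\epsilon C'$ with $C'\in\tC^\imath$ and $\epsilon=\pm1$. Let $M'_{C'}\in\cM'$ be the leading monomial of $C'$, and put $\pi(M_C)=\bS^{-1}(M'_{C'})$. This defines an injection $\pi:\cM\to\cM$, and $\pi(M_C)$ occurs in $C$ with coefficient $\epsilon$. By \eqref{eq:tri}, $\pi(M)\le M$ for all $M$. An injection of a well-founded poset with this property is the identity. So $\epsilon$ is the coefficient of $M_C$ in $C$, which is $1$.

Finally, by \cite[Theorem G]{WZ23} and the comment after \eqref{eq:Ti}, the relations of $\Br(W_\bullet)\rtimes\Br(W^\circ)$ hold up to rescalings that preserve $\tUi$. Such a rescaling multiplies both summands of $B_i$ by the same scalar. So it fixes the $\Upsilon_J$ and acts on each element of $\tC^\imath$ by a scalar. Both sides of each relation permute $\tC^\imath$, so these scalars are $1$.
\end{proof}

\section{Dual canonical basis for Drinfeld doubles}\label{sec:double}

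In this section we apply the preceding results to two conjectures of Berenstein and Greenstein.

\subsection{Central elements}

Adjoin to $\tU$ the elements $K_\mu,K'_\mu$ for all integral weights $\mu$. For dominant $\lambda$, let $V(\lambda)$ be the simple module of highest weight $\lambda$ on which $K'_\mu=K_\mu^{-1}$. Put $\lambda'=-w_0\lambda$, and let $\rho$ be the half sum of the positive roots. Define
\begin{equation}\label{eq:z}
z_\lambda=\sum_{\eta,\nu}\ \sum_{\substack{f,g\in\bC^{\rm can}\\|f|=|g|=\nu}}v^{(\nu-2\rho,\eta)}\Tr_{V(\lambda)_\eta}(f^+g^-)\;(f^*)^-K_{-\eta}K'_{\eta-\nu}(g^*)^+ .
\end{equation}
This element has bidegree $(0,0)$. Modulo the relations $K'_\mu=K_\mu^{-1}$, it is the central element attached to the quantum trace of $V(\lambda)$; see \cite[6.20--6.26]{Jan96}. It acts on $V(\xi)$ by the scalar $\sum_\eta\dim V(\lambda)_\eta\,v^{-2(\eta,\xi+\rho)}$.

The modules $V(\xi)$ separate the elements of any fixed bidegree. Hence $z_\lambda$ is central, the $z_\lambda$ multiply like the characters of the $V(\lambda)$, and $\omega(z_\lambda)=z_{\lambda'}$. Evaluating on lowest weight vectors gives $\ov{z_\lambda}=z_\lambda$. Up to a central Cartan factor, the $z_\lambda$ are the elements $C_V$ of \cite[Conjecture 1.26]{BG17a}.

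\begin{lemma}\label{lem:trz}
For dominant $\xi\in Q$ we have $\tr(z_\xi)=v^{-(\xi,\xi+2\rho)}\dim V(\xi)_0$.
\end{lemma}

\begin{proof}
By \eqref{eq:cartan}, only the summands of \eqref{eq:z} with $\eta=\nu$ contribute, and
\[
\tr\big((f^*)^-K_{-\nu}(g^*)^+\big)=v^{-(\nu,\nu)}\varphi(f^*,g^*).
\]
Put $\Xi_\nu=\sum_{|g|=\nu}g^-(g^*)^+$, and let $\Xi$ act on $V(\xi)_\mu$ as $\sum_\nu v^{-(\nu,\mu+2\rho)}\Xi_\nu$. Summing over $f$ and using the cyclicity of the trace, we get $\tr(z_\xi)=\Tr_{V(\xi)_0}(\Xi)$.

The operator $\Xi$ is a form of the quantum Casimir, and we compute it. With $Y_\nu=\sum_{|g|=\nu}g^-E_i(g^*)^+$, formula \eqref{eq:comm} gives, on $V(\xi)_\mu$,
\[
E_i\Xi_\nu=Y_\nu-v^{(\alpha_i,\mu+\alpha_i)}Y_{\nu-\alpha_i}+v^{-(\alpha_i,\mu+\nu)}\Xi_{\nu-\alpha_i}E_i .
\]
The terms $Y_\nu$ cancel in the sum over $\nu$, leaving $E_i\Xi=v^{-2(\alpha_i,\mu+\alpha_i)}\Xi E_i$. Since $\Xi=1$ on the highest weight space, descending induction shows that $\Xi$ acts on $V(\xi)_\mu$ by $v^{(\mu,\mu+2\rho)-(\xi,\xi+2\rho)}$.
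\end{proof}

\begin{theorem}\label{thm:center}
For dominant $\lambda$, we have $(-1)^{\hgt(\lambda+\lambda')}K_\lambda K'_{\lambda'}z_\lambda\in\tC$.
\end{theorem}

\begin{proof}
Put $y=K_\lambda K'_{\lambda'}z_\lambda$. In \eqref{eq:z}, both $\eta$ and $\eta-\nu$ are weights of $V(\lambda)$, and the traces lie in $\Z[v^{\pm1}]$. So $y\in\tU_\cZ$. It is bar-invariant, and $D(y)=(K_\lambda K'_{\lambda'})^{-1}z_{\lambda'}$. By Lemma~\ref{lem:trz},
\[
\langle y,y\rangle=\tr(z_{\lambda'}z_\lambda)=\sum_\xi[V(\lambda')\otimes V(\lambda):V(\xi)]\,\dim V(\xi)_0\;v^{-(\xi,\xi+2\rho)}.
\]
The summand $\xi=0$ equals $1$, and the others lie in $v^{-1}\Z[v^{-1}]$. By Theorem~\ref{thm:char}, $y\in\pm\tC$.

To find the sign, consider the largest $\nu$ in \eqref{eq:z}, namely $\nu=\lambda+\lambda'$, for which $\eta=\lambda$. Exactly one pair $(f,g)$ contributes: the canonical basis elements that carry the highest weight vector to the lowest one and back. Since $\theta_i^+$ and $-\theta_i^-$ are the usual Chevalley generators, its trace is $(-1)^{\hgt\nu}$. On the other hand, by Theorem~\ref{thm:known}, the term of largest height in an element of $\tC$ is $\kappa\,b_-^-b_+^+$ times a power of $v^{\frac12}$. This determines the sign.
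\end{proof}

\subsection{Positivity}\label{sec:pos}

It is conjectured in \cite[Conjecture 1.21]{BG17a} that, in every finite type, the products $b_-^-b_+^+$ with $b_\pm\in\bC$ have coefficients in $\N[v^{\pm1}]$ with respect to $\tC$. The diagonal case of the conjecture in \cite[Remark 4.11]{CLPRW} asserts the same for the elements $b_+\otimes b_-$.

\begin{proposition}\label{prop:pos}
If either conjecture holds for $\tU$, then for all $i\in\I$ and $g'\in\bC^{\rm can}$ the product $\theta_ig'$ has coefficients in $\N[v^{\pm1}]$ with respect to $\bC^{\rm can}$.
\end{proposition}

\begin{proof}
Let $m$ be the coefficient of $g$ in $\theta_ig'$; it is bar-invariant. Let $b,b'\in\bC$ correspond to $g,g'$. By \eqref{eq:ihopf}, $F_ib^+=b\otimes\vartheta_i+r_i(b)^+K_i$. So $K_i'\diamond b'^+$ has the same coefficient $p$ in the expansions of $F_ib^+$ and $b\otimes\vartheta_i$ with respect to $\tC$, and $p\in v^{-1}\Z[v^{-1}]$. Its coefficient in $b^+F_i=\ov{F_ib^+}$ is $\ov p$.

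By \eqref{eq:comm} and duality, $\ov p-p$ equals $(v_i-v_i^{-1})m$ up to a power of $v^{\frac12}$. If $m\neq0$, this power is $1$, since both expressions change sign under bar. Thus
\[
m=(\ov p-p)\sum_{k\ge0}v_i^{-2k-1}.
\]
If $p\in\N[v^{-1}]$, then the coefficients of $v^n$ in $m$ are nonnegative for $n\geq0$. By bar invariance, they all are.
\end{proof}

Yamane \cite{Yam94} found a product $\theta_ig'$ with a negative coefficient in type $G_2$; see Tsuchioka's account \cite{Tsu}. We quote this computation and have not repeated it. Together with Proposition~\ref{prop:pos}, it shows that both conjectures fail in type $G_2$.

\end{document}
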